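\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Critical norm blow-up for the Landau--Lifshitz--Gilbert equation]
{Critical norm blow-up rates and partial regularity
for the Landau--Lifshitz--Gilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical norm $\|\nabla u(\cdot,t)\|_{L^n}$ is unbounded
at every finite-time singularity of the Landau--Lifshitz--Gilbert equation
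in $\R^n$, $n\geq3$, with a triple logarithmic rate along a sequence of times.
No symmetry is assumed, and the gyroscopic term may be arbitrarily large.
If the weak $L^n$-norm stays bounded, we obtain a logarithmic rate
at all late times, which is optimal.

We follow the strategy of Barker, Miura and Takahashi, which combines
time-averaged $\eps$-regularity with quantitative Carleman inequalities.
Here there is no parabolic monotonicity formula, and the principal part is
not the heat operator. We prove an $\eps$-regularity theorem in every dimension
and a quantitative backward uniqueness theorem in a half-space for operators
with complex principal part. The first of these also yields global partially
regular weak solutions in all dimensions, extending results known for $n\leq4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper concerns the Landau--Lifshitz--Gilbert equation
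\begin{equation}\label{eq:LLG}
 u_t=\Delta u+|\nabla u|^2u+\beta\,u\times\Delta u,
 \qquad u:\R^n\times(0,T)\to\bS^2,
\end{equation}
the basic evolution equation of micromagnetics. Here $n\geq3$,
time is normalized so that the damping coefficient is one, and $\beta\in\R$
is arbitrary. We also treat the more general system
\begin{equation}\label{eq:main}
 u_t=(I+J(u))\tau(u),\qquad u:\R^n\times(0,T)\to N.
\end{equation}
In \eqref{eq:main}, $N$ is a closed submanifold of a Euclidean space,
$\tau(u)$ is the tangential part of $\Delta u$, and $J$ is a smooth field of
skew-symmetric endomorphisms of $TN$. Equation \eqref{eq:LLG} corresponds to
$J(y)=\beta\,y\times{}$, and the harmonic map heat flow to $J=0$.
The scaling $u(x,t)\mapsto u(\lambda x,\lambda^2t)$ preserves both
\eqref{eq:main} and the norm $\|\nabla u\|_{L^n(\R^n)}$.

Melcher \cite{Me12} proved that solutions of \eqref{eq:LLG} are global and
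smooth if this norm is initially small; see \cite{LLW15} for small data in a
Morrey space. On the other hand, Ding and Wang \cite{DW07} showed that
singularities can form in dimensions three and four.
This leads to the following question.

\begin{question}\label{que:1}
Must $\|\nabla u(\cdot,t)\|_{L^n(\R^n)}$ be unbounded at a finite blow-up time?
How fast must it grow?
\end{question}

For the three-dimensional Navier--Stokes equations, the first part of the
analogous question was answered by Escauriaza, Seregin and \v{S}ver\'ak
\cite{ESS03}, and Tao \cite{Ta21} gave a rate. Further quantitative results
include \cite{BPo26,BP21,Pa22}. Barker, Miura and Takahashi \cite{BMT24}
obtained a quadruple logarithmic rate for the energy supercritical heat equation
and suggested that their method should apply to other parabolic problems.

For $J=0$, Wang \cite{Wa08} proved that the $L^n$-norm is unbounded, without
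a rate. His proof uses Struwe's monotonicity formula \cite{St88} and backward
uniqueness for the heat operator, and neither is available when $J\neq0$.
Although many continuation criteria are known for \eqref{eq:LLG} and related
systems (see \cite{LZ26} and its references), to our knowledge both parts of
Question \ref{que:1} have been open for every $\beta\neq0$ and every $n\geq3$.

The missing monotonicity formula also limits the theory of weak solutions.
For $J=0$, Chen and Struwe \cite{CS89} constructed global partially regular
solutions in all dimensions. For \eqref{eq:LLG}, weak solutions were
constructed in \cite{AS92}. Following an observation of Moser \cite{Mo02},
partially regular ones were obtained by Melcher \cite{Me05} for $n=3$
and by Wang \cite{Wa06} for $n\leq4$. As far as we know, the remaining
dimensions have been open since then.

\begin{question}\label{que:2}
Does \eqref{eq:LLG} have global partially regular weak solutions for arbitrary
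finite energy data when $n\geq5$?
\end{question}

\subsection{Statement of results}
Throughout the paper $n\geq3$, and constants depend only on $n$, $N$ and $J$
unless stated otherwise. Our first theorem answers Question \ref{que:1}
in all Lorentz spaces $L^{n,p}$ with $p<\infty$. Recall that $L^{n,n}=L^n$.

\begin{theorem}\label{thm:rate}
There is $c>0$ such that every classical solution of \eqref{eq:main}
which blows up at a time $T<\infty$ satisfies
\[
 \limsup_{t\to T}\frac{\|\nabla u(\cdot,t)\|_{L^{n,p}(\R^n)}}
 {\bigl(\log\log\log\frac1{T-t}\bigr)^c}=\infty
 \qquad\mbox{for all }n\leq p<\infty.
\]
\end{theorem}

The rate appears to be new even for the harmonic map heat flow.
Under a bound in $L^{n,\infty}$, a much stronger conclusion holds.

\begin{theorem}\label{thm:log}
There are $C,M_0>0$ with the following property. Let $u$ be a classical solution
of \eqref{eq:main} which blows up at $T<\infty$, and suppose that
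$\|\nabla u(\cdot,t)\|_{L^{n,\infty}}\leq M$ on $(0,T)$, where $M\geq M_0$. Then
\[
 \int_{\{|\nabla u(\cdot,t)|>t^{-1/2}\}}|\nabla u(x,t)|^n\,dx
 \geq e^{-e^{M^C}}\log\frac{t}{T-t}
 \qquad\mbox{whenever }0<T-t\leq e^{-e^{M^C}}T.
\]
\end{theorem}

The weak bound shows that this integral is at most
$M^n(1+n\log_+(t^{1/2}\|\nabla u(\cdot,t)\|_{L^\infty}))$. Hence the logarithmic
rate is attained by any blow-up solution with
$|\nabla u|\leq C(|x|+\sqrt{T-t})^{-1}$. Fan's self-similar harmonic map
flows for $3\leq n\leq6$ are examples \cite{Fa99}.

Our third theorem answers Question \ref{que:2} on the flat torus.

\begin{theorem}\label{thm:partial}
Let $\beta\in\R$ and $u_0\in H^1(\T^n;\bS^2)$. Then \eqref{eq:LLG} has a global
weak solution with initial data $u_0$ which is smooth outside a relatively
closed set $\Sigma\subset\T^n\times(0,\infty)$. The set $\Sigma$ has locally
finite $n$-dimensional parabolic Hausdorff measure, and each of its time slices
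has finite $(n-2)$-dimensional Hausdorff measure.
\end{theorem}

Theorems \ref{thm:rate} and \ref{thm:log} follow from a lower bound
for the distribution function of $\nabla u$ at a single time.

\begin{proposition}[Main quantitative estimate]\label{pro:main}
There are $C_0,M_0>0$ with the following property. Let $u$ be a classical
solution of \eqref{eq:main}, let $t\in(0,T)$, and suppose that
\begin{equation}\label{eq:weak}
 \|\nabla u(\cdot,s)\|_{L^{n,\infty}(\R^n)}\leq M
\end{equation}
for $0<s\leq t$, where $M\geq M_0$. Put $\delta:=\exp(-\exp(M^{C_0}))$. Then
\[
 \lambda^n\bigl|\{|\nabla u(\cdot,t)|>\lambda\}\bigr|\geq\delta
 \qquad\mbox{for }t^{-1/2}\leq\lambda<\delta\|\nabla u(\cdot,t)\|_{L^\infty}.
\]
\end{proposition}

\subsection{Comparison with previous literature}
The plan of the proof comes from \cite{BMT24}, which builds on
\cite{BP21,Pa22,Ta21}. An $\eps$-regularity criterion for a time-averaged
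quantity shows that concentration at a small scale forces concentration at every
larger scale. Carleman inequalities show that each of these scales leaves a
trace at the final time, and the traces are then added.
Three obstacles arise for \eqref{eq:main}.

The first is $\eps$-regularity, which in \cite{BMT24} rests on the Giga--Kohn
monotonicity formula. The substitute used in \cite{Me05,Mo02,Wa06} is an elliptic
monotonicity formula on time slices. Its error involves
$r^{4-n}\int_{B(x,r)}|\tau(u)|^2$, which the dissipation controls only if
$n\leq4$. We do not try to control this error everywhere. We remove the balls on
which it is large and show that the energy in them is small \emph{compared with
the dissipation}, hence negligible after averaging in time. Outside these balls
we absorb the nonlinearity by a pointwise interpolation inequality of Hedberg
type \cite{He72}. For related uses of interpolation in the theory of harmonic
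maps, see \cite{Mo15}.

The second obstacle is the principal part. The Carleman inequalities of
\cite{BMT24,ESS03,Pa22,Ta21} concern the heat operator, whereas we need
$\partial_t-(1+i\beta)\Delta$ with $\beta$ large. We start from the commutator
calculation of \cite{EKPV08}. For backward uniqueness we use a weight of the
form $\kappa x_1/(\epsilon-t)+\kappa^2\theta(\epsilon-t)$, for which all terms
containing $\beta$ cancel.

The third obstacle, also met in \cite{BMT24,Pa22}, is the absence of known
epochs of regularity in high dimensions. As in those papers, we pass through thin
regions of regularity. However, we replace their annuli by a half-space lying
just beyond an extreme point of the concentration set. This avoids pigeonholing
over spatial scales and saves one exponential. Backward uniqueness in a
half-space for the heat operator is due to \cite{ESS03}.

\subsection{Final remarks}
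We do not know whether the upper limit in Theorem \ref{thm:rate} can be replaced
by a limit, and we do not claim that the triple logarithm is optimal.
The restriction $n\geq3$ is necessary, since for $n=2$ the critical norm is
controlled by the energy.

\subsection{Organization of the paper}
Section \ref{sec:eps} contains the $\eps$-regularity theory, and Section
\ref{sec:est} its consequences under \eqref{eq:weak}. Section \ref{sec:Carl}
treats Carleman inequalities. We prove Proposition \ref{pro:main} in Section
\ref{sec:prmain} and the three theorems in Section \ref{sec:proof}.

\subsection{Notation}
We write $x=(x_1,x')$ and $z=(x,t)$. The ball of center $x$ and radius $r$ is
$B(x,r)$, and $Q(z,r):=B(x,r)\times(t-r^2,t]$. Centers at the origin are omitted.
The Hardy--Littlewood maximal operator is $\cM$. We set
\[
 \cE(z,r):=r^{-n}\iint_{Q(z,r)}|\nabla u|^2,\qquad
 \|g\|_{L^{n,p}}:=\bigl\|\lambda|\{|g|>\lambda\}|^{1/n}
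 \bigr\|_{L^p((0,\infty),d\lambda/\lambda)}.
\]
The bound \eqref{eq:weak} implies, for every measurable set $U$, that
\begin{equation}\label{eq:holder}
 \int_U|\nabla u(x,s)|^2\,dx\leq CM^2|U|^{1-\frac2n}.
\end{equation}

\subsection{Notions of solutions}
A \emph{classical solution} is a smooth solution on $\R^n\times(0,T)$ whose
gradient is bounded on $\R^n\times I$ for every compact $I\subset(0,T)$.
It \emph{blows up at $T$} if
$\limsup_{t\to T}\|\nabla u(\cdot,t)\|_{L^\infty}=\infty$.
A \emph{global weak solution} of \eqref{eq:LLG} is a map
$u\in L^\infty(0,\infty;H^1(\T^n;\bS^2))$ with $u_t\in L^2$ which satisfies
$u_t=\Delta u+|\nabla u|^2u+\beta\dv(u\times\nabla u)$ in distributions.

\section{Quantitative $\eps$-regularity}\label{sec:eps}
This section is devoted to the following result, which requires no critical
bound and no upper bound on the dimension.

\begin{proposition}[Quantitative $\eps$-regularity]\label{pro:eps}
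There are $\eps_0,C>0$ such that, if $u$ is a smooth solution of \eqref{eq:main}
in $\overline{Q(z,r)}$ and $\cE(z,r)\leq\eps_0$, then
\[
 r|\nabla u(z)|\leq C\,\cE(z,r)^{\frac1{n+4}}.
\]
\end{proposition}

Extend $J$ by zero on normal vectors and put $A:=I+J$, so that
$A\xi\cdot\xi=|\xi|^2$. Since $|\Delta u-\tau(u)|\leq C|\nabla u|^2$, we have
\begin{equation}\label{eq:div}
 u_t=A(u)\Delta u+O(|\nabla u|^2)=\dv(A(u)\nabla u)+O(|\nabla u|^2).
\end{equation}
Moreover $u_t\cdot\Delta u=|\tau(u)|^2$ and $|u_t|\leq C|\tau(u)|$. Hence,
for a cut-off function $\chi=\chi(x)$,
\begin{equation}\label{eq:energy}
 \frac{d}{dt}\int\chi^2|\nabla u|^2+\int\chi^2|\tau(u)|^2
 \leq C\int|\nabla\chi|^2|\nabla u|^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:energy2}
 \sup_{-1<t<0}\int_{B(1)}|\nabla u|^2
 +\iint_{Q(1)}\bigl(|u_t|^2+|\tau(u)|^2\bigr)\leq C\cE(0,2).
\end{equation}

\begin{lemma}\label{lem:higher}
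If $u$ is a smooth solution with $|\nabla u|\leq2/r$ in $Q(z,r)$, then
$r^2|\nabla^2u|+r^3|\partial_t\nabla u|\leq C$ in $Q(z,r/2)$.
Consequently $\cE(z,r)\geq c(r|\nabla u(z)|)^{n+4}$.
\end{lemma}

\begin{proof}
Let $r=1$. By \eqref{eq:div}, the spatial mollification of $u$ at scale
$\varrho$ has time derivative $O(1/\varrho)$. Thus $u$, and with it $A(u)$, is
locally $1/2$-H\"older continuous in $t$. Interior $L^p$ and Schauder estimates
for strongly parabolic systems \cite{Sc96} now bound all derivatives. Finally,
$|\nabla u|\geq m/2$ in $Q(z,cm)$, where $m=|\nabla u(z)|$.
\end{proof}

The next lemma is the main step. We state it abstractly because it will be used
twice. Put $q:=2n/(n+2)$, so that $1<q<2$, $2q<n$ and $q'=2n/(n-2)$.
Let $0\leq\mu\in L^q(B(1))$ and $f\in L^2(B(1))$, both extended by zero, and set
\[
 E:=\int\mu,\quad H:=\int(\mu+|f|^2),\quad G:=\mu+|f|,\quad
 \Theta(x,r):=r^{2-n}\int_{B(x,r)}\mu .
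\]

\begin{lemma}\label{lem:split}
Assume the following two conditions.
\begin{enumerate}
\item[(a)] For $x\in B(1/2)$ and $0<s<r\leq1/2$,
\[
 \Theta(x,s)^{\frac12}\leq\Theta(x,r)^{\frac12}
 +\int_s^r\varrho^{1-\frac n2}\|f\|_{L^2(B(x,\varrho))}\,d\varrho .
\]
\item[(b)] For almost every $x\in B(1/2)$, whenever $\gamma\in(0,1]$ satisfies
$\Theta(x,r)\leq\gamma^2$ and $r^{2-n}\int_{B(x,r)}|f|\leq\gamma$ for all $r>0$,
we have
\[
 \mu(x)\leq C\gamma\bigl(\cM G(x)+H^{\frac12}\bigr)+CH .
\]
\end{enumerate}
Then for each $\eta>0$ there is $\eps>0$, depending only on $n$, $\eta$ and the
constant in {\rm(b)}, such that $E\leq\eps$ implies
\[
 \mu=\mu_1+\mu_2\ \mbox{ in }B(1/4),\qquad
 \|\mu_1\|_{L^q}\leq\eta H^{\frac12},\qquad \|\mu_2\|_{L^1}\leq\eta H .
\]
\end{lemma}

\begin{proof}
We shall choose a small $\delta>0$ and then $\eps\leq\min(\delta^4,\eta^2)$.
If $H>\eps^{1/2}$, take $\mu_1=0$. We therefore assume that
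$H\leq\eps^{1/2}\leq\delta^2$.

\noindent\textbf{Step 1: exceptional balls}

For $x\in B(1/2)$, let $s(x)$ be the largest $s\in[0,1/2]$ such that
$\int_{B(x,s)}|f|^2\geq\delta^2s^{n-2q}$. Then
$s(x)\leq s_0:=(\eps^{1/2}\delta^{-2})^{1/(n-2q)}$, and we may assume
$s_0<1/16$. For $\varrho>s(x)$, the integrand in (a) is at most
$\delta\varrho^{1-q}$, which is integrable at zero. Hence
\begin{equation}\label{eq:morrey}
 \Theta(x,r)\leq C\delta^2\qquad\mbox{for all }r>0\mbox{ with }r\geq s(x).
\end{equation}
By Vitali's lemma there are disjoint balls $B_i=B(x_i,s_i)$, $s_i=s(x_i)>0$,
such that the balls $5B_i$ cover $\{s>0\}$. They satisfy
$\delta^2\sum s_i^{n-2q}\leq H$. Put $h:=\delta^2\sum s_i^{-2}\mathbf 1_{B_i}$.
Then
\begin{equation}\label{eq:h}
 \int_{8B_i}\mu\leq C\int_{B_i}h,\qquad
 \|h\|_{L^1}\leq Cs_0^{2q-2}H,\qquad
 \|h\|_{L^q}\leq CH^{\frac1q}\leq CH^{\frac12}.
\end{equation}

\noindent\textbf{Step 2: a weighted maximal inequality}

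Set $d(x):=(1/2-|x|)_+$ and
$\zeta(x):=\min\{d(x),\inf_i\dist(x,5B_i)/s_i\}$. We claim that
\begin{equation}\label{eq:wmax}
 \zeta^n\cM\mu\leq C\bigl(\cM(\zeta^n\mu)+\cM h+H\bigr).
\end{equation}
Fix $x$ with $\zeta(x)>0$ and consider $\zeta(x)^nr^{-n}\int_{B(x,r)}\mu$.
For $r\geq d(x)/2$ this is at most $CH$. Let $r<d(x)/2$. The part of the ball
where $\zeta\geq\zeta(x)/2$ contributes at most $C\cM(\zeta^n\mu)(x)$.
Any other point $y$ of the ball has $d(y)\geq d(x)/2$, so there is an index $i$
with $\dist(y,5B_i)<s_i\zeta(x)/2$. For such an index,
\[
 y\in6B_i\qquad\mbox{and}\qquad r>s_i\zeta(x)/2 .
\]
If all these indices satisfy $s_i\leq r$, then the corresponding $B_i$ lie in
$B(x,8r)$. By \eqref{eq:h}, the remaining points contribute at most $C\cM h(x)$.
If one of them satisfies $s_i>r$, then $B(x,r)\subset8B_i$ and
$B_i\subset B(x,8s_i)$. In that case
\[
 \zeta(x)^nr^{-n}\int_{B(x,r)}\mu\leq Cs_i^{-n}\int_{B_i}h\leq C\cM h(x).
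\]
This proves \eqref{eq:wmax}.

\noindent\textbf{Step 3: absorption}

Where $\zeta>0$ we have $s(x)=0$. By \eqref{eq:morrey} and the definition of
$s(x)$, condition (b) applies there with $\gamma=C\delta$. Multiply (b) by
$\zeta^n$ and use \eqref{eq:h}, \eqref{eq:wmax} and the maximal theorem to obtain
\[
 \|\zeta^n\mu\|_{L^q}\leq C\delta\|\zeta^n\mu\|_{L^q}+C\delta H^{\frac12}+CH .
\]
Thus $\|\zeta^n\mu\|_{L^q}\leq C\delta H^{1/2}$ if $\delta$ is small. In $B(1/4)$
put $\mu_1:=\mu\mathbf 1_{\{\zeta\geq1/4\}}$. The remainder $\mu_2$ vanishes
outside $\bigcup6B_i$, so $\|\mu_2\|_{L^1}\leq Cs_0^{2q-2}H$.
It remains to choose $\delta$ and then $\eps$ small.
\end{proof}

\begin{lemma}\label{lem:verify}
If $u:\overline{B(1)}\to N$ is smooth, then $\mu=|\nabla u|^2$ and $f=\tau(u)$
satisfy {\rm(a)} and {\rm(b)}.
\end{lemma}

\begin{proof}
Multiplying $\Delta u$ by the tangent vector $(y-x)\cdot\nabla u$ gives
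Pohozaev's inequality
\begin{equation}\label{eq:poho}
 r\int_{\partial B(x,r)}\mu-(n-2)\int_{B(x,r)}\mu
 \geq-2r\int_{B(x,r)}|f||\nabla u|.
\end{equation}
Hence $\partial_r\Theta\geq-2r^{1-n/2}\|f\|_{L^2(B(x,r))}\Theta^{1/2}$, and (a)
follows. Let $m$ be the supremum of the averages of $|\Delta u|$ over $B(x,r)$,
$r\leq1/8$. For $\varrho\leq1/8$, Green's representation formula gives
\[
 |\nabla u(x)|\leq\frac{C}{\varrho^n}\int_{B(x,\varrho)}|\nabla u|
 +C\int_{B(x,\varrho)}\frac{|\Delta u(y)|}{|x-y|^{n-1}}\,dy
 \leq\frac C\varrho\,\Theta(x,\varrho)^{\frac12}+C\varrho m .
\]
Under the hypothesis of (b), the choice $\varrho=\min\{1/8,(\gamma/m)^{1/2}\}$
yields
\begin{equation}\label{eq:hedberg}
 |\nabla u(x)|^2\leq C\gamma m+CH .
\end{equation}
Since $m\leq C\cM G(x)$, this proves (b).
\end{proof}

\begin{lemma}\label{lem:decay}
There are $\eps_1>0$ and $\theta\in(0,1/32)$ such that, for smooth solutions of
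\eqref{eq:main}, $\cE(z,r)\leq\eps_1$ implies
$\cE(z,\theta r)\leq\frac12\cE(z,r)$.
\end{lemma}

\begin{proof}
Fix a small $\theta$ and suppose that the conclusion fails, with $z=0$ and $r=2$,
for solutions $u_k$ with $e_k:=\cE(0,2)\to0$. Let $a_k$ be the mean of $u_k$ over
$Q(1)$, and put $v_k:=e_k^{-1/2}(u_k-a_k)$ and $g_k:=e_k^{-1/2}\tau(u_k)$.
By \eqref{eq:energy2}, along a subsequence we have $a_k\to a\in N$,
$v_k\to v$ weakly in $H^1(Q(1))$ and strongly in $L^2(Q(1))$, and
$g_k\rightharpoonup g$ in $L^2(Q(1))$. The quadratic terms disappear in the
limit, so $\Delta v=g$ and $v_t=A(a)\Delta v$.

Let a bar denote the mean over $B(1)$ at a fixed time. Let $H_k(t)$ be the
quantity $H$ for $u_k(\cdot,t)$. By \eqref{eq:energy2}, the energy $E$ tends to
zero uniformly in $t$, and $\int_{-1}^0H_k\,dt\leq Ce_k$. Given $\eta>0$,
Lemmas \ref{lem:split} and \ref{lem:verify} and Sobolev's inequality show that,
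for large $k$ and every $t$,
\[
 \int_{B(1/4)}|\nabla u_k|^2|u_k-\bar u_k|
 \leq\|\mu_1\|_{L^q}\|u_k-\bar u_k\|_{L^{q'}}+C\|\mu_2\|_{L^1}\leq C\eta H_k(t).
\]
The time integral of the left side is therefore $o(e_k)$.

Take $\chi\in C_0^\infty(B(1/8))$ with $0\leq\chi\leq1$ and $\chi=1$ on
$B(1/16)$. Testing $\Delta u_k=\tau(u_k)+O(|\nabla u_k|^2)$ with
$\chi^2(u_k-\bar u_k)$ gives
\begin{equation}\label{eq:strong}
 \iint_{Q(1)}\chi^2|\nabla v_k|^2
 =-\iint_{Q(1)}\bigl(2\chi\nabla\chi\cdot\nabla v_k+\chi^2g_k\bigr)
 \cdot(v_k-\bar v_k)+o(1).
\end{equation}
The right side converges to $\iint\chi^2|\nabla v|^2$. Hence
$\nabla v_k\to\nabla v$ strongly in $L^2(Q(1/16))$. Interior estimates for the
limiting linear system give
$(2\theta)^{-n}\iint_{Q(2\theta)}|\nabla v|^2\leq C\theta^2$, with $C$
independent of $a$ and $\theta$. This is a contradiction if $C\theta^2<1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:eps}]
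Let $z=0$ and $r=1$. If $2^n\eps_0\leq\eps_1$, iteration of Lemma
\ref{lem:decay} gives $\cE(z',\varrho)\leq C\eps_0$ for all
$z'\in\overline{Q(1/2)}$ and $\varrho\leq1/2$. We use the standard point
selection argument. Let $\varrho_1\in[0,1/2]$ maximize
$(1/2-\varrho)\max_{\overline{Q(\varrho)}}|\nabla u|$, and let
$L=|\nabla u(z_1)|$ be the maximum of $|\nabla u|$ on $\overline{Q(\varrho_1)}$.
If $(1/2-\varrho_1)L\geq2$, then $|\nabla u|\leq2L$ in $Q(z_1,1/L)$.
Lemma \ref{lem:higher} then gives $\cE(z_1,1/L)\geq c$, which is impossible for
small $\eps_0$. Thus $|\nabla u|\leq8$ in $Q(1/4)$, and the last assertion of
Lemma \ref{lem:higher} completes the proof.
\end{proof}

The rest of this section is needed only for Theorem \ref{thm:partial}.
For $\kappa>0$ consider the penalized equation for $\R^3$-valued maps,
\begin{equation}\label{eq:pen}
 u_t-\beta u\times u_t=(1+\beta^2)f,\qquad f:=\Delta u+\psi u,\qquad
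 \psi:=\kappa^{-2}(1-|u|^2).
\end{equation}
We consider solutions with $|u|\leq1$ and $u_t,\nabla^2u\in L^2_{\rm loc}$.
Put $\mu:=|\nabla u|^2+\kappa^2\psi^2/2$, and define $\cE_\kappa$ like $\cE$,
with $\mu$ in place of $|\nabla u|^2$. Since $u_t\cdot f=|u_t|^2/(1+\beta^2)$,
estimate \eqref{eq:energy2} holds with $\mu$, $f$ and $\cE_\kappa$ in place of
$|\nabla u|^2$, $\tau(u)$ and $\cE$.

\begin{lemma}\label{lem:decaypen}
There are $\eps_2>0$ and $\theta\in(0,1/32)$ such that, for these solutions,
$\cE_\kappa(z,r)\leq\eps_2$ and $\kappa\leq\eps_2r$ imply
$\cE_\kappa(z,\theta r)\leq\frac12\cE_\kappa(z,r)$.
\end{lemma}

\begin{proof}
We normalize $z=0$ and $r=2$, and may assume $\kappa\leq1$.

\noindent\textbf{Step 1: conditions (a) and (b)}

For almost every time $u\in H^2\cap L^\infty$, so $\mu\in L^2(B(1))$.
Inequality \eqref{eq:poho} still holds, because the potential adds the
nonnegative term $\int_{B(x,r)}\kappa^2\psi^2$ to its right side.
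This gives (a). Computing $\Delta|u|^2$, we find
\[
 \psi-\tfrac12\kappa^2\Delta\psi=|\nabla u|^2+\kappa^2\psi^2+u\cdot f\leq2G
 \qquad\mbox{in }B(1).
\]
Let $Y$ be the kernel of $(1-\frac12\kappa^2\Delta)^{-1}$. It is positive and
radially decreasing, with $\int Y=1$ and $\int Y(y)|y|^{-1}dy=C/\kappa$.
Both $Y$ and $\nabla Y$ are bounded on $\{|y|\geq1/8\}$, uniformly in $\kappa$.
Inserting a cut-off equal to one on $B(7/8)$, and using
$\|\psi\|_{L^2}\leq CH^{1/2}/\kappa$, we obtain
\begin{equation}\label{eq:psi}
 0\leq\psi\leq2Y*G+C\kappa H^{\frac12}\qquad\mbox{in }B(3/4).
\end{equation}
The convolution of $Y$ with the normalized indicator of a centered ball is again
a radially decreasing probability density. Therefore \eqref{eq:hedberg} holds
with $m\leq C\cM G(x)+CH^{1/2}$. Under the hypothesis of (b), the average of $G$
over $B(x,r)$ is at most
$\min\{C\gamma r^{-2},\cM G(x)\}\leq C(\gamma\cM G(x))^{1/2}/r$. Hence
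$\kappa\,Y*G(x)\leq C(\gamma\cM G(x))^{1/2}$, and \eqref{eq:psi} gives the bound
in (b) for $\kappa^2\psi^2$ as well.

\noindent\textbf{Step 2: the penalty terms}

Let $\chi$ be as in the proof of Lemma \ref{lem:decay}, and let $\varphi$ be
either $1-|u|^2$ or $u\cdot(u-\bar u)$. In both cases $|\varphi|\leq2$ and
$\|\varphi\|_{L^{q'}(B(1))}\leq CE^{1/2}$. Note that
\[
 2u\cdot(u-\bar u)=|u-\bar u|^2-(1-|u|^2)
 +\overline{|u-\bar u|^2}+\overline{1-|u|^2}.
\]
Since $u$ is bounded and $q'>2$, Sobolev's inequality then gives
$\|\varphi\|_{L^2(B(1))}\leq C(\kappa+E^\sigma)E^{1/2}$ for some
$\sigma\in(0,1/2]$. By \eqref{eq:psi},
\[
 \int\chi^2\psi|\varphi|\leq2\int G\;Y*(\chi^2|\varphi|)+C\kappa H.
\]
Split $\mu$ in $B(1/4)$ by Lemma \ref{lem:split}. Outside $B(1/4)$ use
$Y*(\chi^2|\varphi|)\leq CE^{1/2}$, and estimate the contribution of $f$ in $L^2$.
For $E\leq\eps(\eta)$ we obtain
\begin{equation}\label{eq:pensmall}
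 \int\chi^2\psi|\varphi|\leq C(\eta+\kappa+E^\sigma)H .
\end{equation}

\noindent\textbf{Step 3: compactness}

Repeat the proof of Lemma \ref{lem:decay} with $e_k:=\cE_{\kappa_k}(0,2)\to0$,
$\kappa_k\to0$ and $g_k:=e_k^{-1/2}f_k$. Now $|a|=1$. The first choice of
$\varphi$ in \eqref{eq:pensmall} shows that
$\iint\chi^2\kappa_k^2\psi_k^2=o(e_k)$. The second shows that
\eqref{eq:strong} holds. The $L^2$ bound for the second choice also gives
$a\cdot(v-\bar v)=0$. Passing to the limit in
$\dv(u_k\times\nabla v_k)=u_k\times g_k$ and in \eqref{eq:pen}, we find
\[
 a\times(\Delta v-g)=0,\qquad v_t-\beta a\times v_t=(1+\beta^2)g .
\]
Thus $\nabla v_k$ converges strongly in $L^2(Q(1/16))$ as before. The component
of $v$ orthogonal to $a$ has the same gradient as $v$ and solves
$v_t=A(a)\Delta v$. We reach the same contradiction.
\end{proof}

\section{Estimates via $\eps$-regularity}\label{sec:est}
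In this section $u$ is a classical solution of \eqref{eq:main}.

\subsection{Propagation of concentration}
The contrapositive of Proposition \ref{pro:eps} gives
\begin{equation}\label{eq:conc}
 \cE(z,r)\geq c\min\{1,r|\nabla u(z)|\}^{n+4}.
\end{equation}
Thus a large gradient at $z$ forces concentration of the time-averaged energy at
every larger scale. Under \eqref{eq:weak}, this can happen in only a few places.

\begin{lemma}\label{lem:cover}
Assume \eqref{eq:weak} on $[t_0-2r^2,t_0]$ with $M\geq1$. Then the set
\[
 \Bigl\{x;\ \max_{t_0-r^2\leq t\leq t_0}|\nabla u(x,t)|\geq1/r\Bigr\}
\]
is covered by at most $K:=\lceil CM^n\rceil$ closed balls of radius $2r$.
\end{lemma}

\begin{proof}
Let $r=1$. Take $k$ points of the set at mutual distances greater than $2$, and
let $U$ be the union of the unit balls about them. By \eqref{eq:conc} and
\eqref{eq:holder},
$ck\leq\int_{t_0-2}^{t_0}\int_U|\nabla u|^2\leq CM^2k^{1-2/n}$.
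Hence $k\leq CM^n$. A maximal family of such points gives the covering.
\end{proof}

\begin{lemma}\label{lem:leray}
If $u$ blows up at $T<\infty$, then
$\|\nabla u(\cdot,t_0)\|_{L^\infty}\geq c(T-t_0)^{-1/2}$ for $0<t_0<T$.
\end{lemma}

\begin{proof}
Let $r^2=T-t_0$. Use \eqref{eq:energy} with $\chi=e^{-|x-x_0|/r}$, which is
justified by Lemma \ref{lem:higher}. Gronwall's inequality gives
$\cE((x_0,t),r/2)\leq Cr^2\|\nabla u(\cdot,t_0)\|_{L^\infty}^2$ for all $x_0$ and
$t_0+r^2/4\leq t<T$. If the right side were at most $\eps_0$, Proposition
\ref{pro:eps} would bound $\nabla u$ up to time $T$.
\end{proof}

\subsection{Half-spaces of regularity}

\begin{proposition}\label{pro:half}
Assume \eqref{eq:weak} on $[-2,0]$ with $M\geq1$, and suppose that
$|\nabla u(\cdot,0)|\geq1$ somewhere. Put $\eta:=1/(K+1)$. After a translation in
space, there are times $\hat t\leq t_*\leq0$ with $\hat t-\eta\geq-1$ such that
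\[
 |\nabla u(0,t_*)|\geq1,\qquad
 |\nabla u|<1\quad\mbox{in }\{x_1>4\}\times[\hat t-\eta,0].
\]
\end{proposition}

\begin{proof}
For $j=0,\dots,K$ let
$S_j:=\{x;\ \max_{-j\eta\leq t\leq0}|\nabla u(x,t)|\geq1\}$.
These sets are nonempty, compact and increasing. By Lemma \ref{lem:cover} they are
all covered by the same $K$ balls of radius $2$. The number of these balls that
meet $S_j$ is nondecreasing in $j$ and lies in $\{1,\dots,K\}$. It is therefore
the same for two consecutive indices $j$ and $j+1$. Translate so that the origin
maximizes $x_1$ on $S_j$. Every ball meeting $S_{j+1}$ also meets $S_j$, so
$S_{j+1}\subset\{x_1\leq4\}$. Take $\hat t=-j\eta$.
\end{proof}

\section{Carleman inequalities}\label{sec:Carl}
We begin with a scalar inequality. Let $P:=\partial_t-(1+i\beta)\Delta$ with
$\beta\in\R$. Let $\phi$ and $\lambda$ be real functions, smooth in $x$, with
$\phi$ of class $C^{1,1}$ and $\lambda$ continuous in $t$.
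For a complex function $v$ put $j:=\operatorname{Im}(\bar v\nabla v)$ and
\begin{align*}
 \mathfrak s&:=(\phi_t+|\nabla\phi|^2)|v|^2-|\nabla v|^2
 +2\beta\nabla\phi\cdot j,\\
 \mathfrak c&:=(\phi_{tt}+4\nabla\phi\cdot\nabla\phi_t)|v|^2
 +4\beta\nabla\phi_t\cdot j\\
 &\qquad+(1+\beta^2)\bigl[4D^2\phi(\nabla v,\nabla\bar v)
 +\bigl(4D^2\phi(\nabla\phi,\nabla\phi)-\Delta^2\phi\bigr)|v|^2\bigr],\\
 \cQ&:=\mathfrak c-2\lambda\mathfrak s-(\lambda^2+\Delta\lambda)|v|^2 .
\end{align*}
If $b\geq1+\beta^2$, then Young's inequality gives
\begin{equation}\label{eq:s}
 \mathfrak s\leq(\phi_t+2b|\nabla\phi|^2)|v|^2-\tfrac12|\nabla v|^2 .
\end{equation}

\begin{lemma}[General Carleman inequality]\label{lem:gen}
Let $W$ be smooth on $\R^n\times[t_-,t_+]$, compactly supported, and zero near
$t=t_-$. Then, with $v=e^\phi W$,
\[
 \iint\cQ\leq\iint e^{2\phi}|PW|^2+\int_{t=t_+}\mathfrak s\,dx .
\]
\end{lemma}

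\begin{proof}
We follow the computation in \cite{EKPV08}. The operator
$\mathsf H=\Delta+|\nabla\phi|^2$ is symmetric, and
$\mathsf D=2\nabla\phi\cdot\nabla+\Delta\phi$ is skew-symmetric. We have
$e^\phi PW=v_t-\mathsf Sv-\mathsf Kv$, where
$\mathsf S=\phi_t+\mathsf H-i\beta\mathsf D$ is symmetric and
$\mathsf K=i\beta\mathsf H-\mathsf D$ is skew-symmetric. In $L^2(\R^n)$,
\[
 \|e^\phi PW\|^2\geq\|\mathsf Sv\|^2
 +\langle(\mathsf S_t+[\mathsf S,\mathsf K])v,v\rangle
 -\frac d{dt}\langle\mathsf Sv,v\rangle .
\]
Furthermore,
\[
 \mathsf S_t+[\mathsf S,\mathsf K]=\phi_{tt}+4\nabla\phi\cdot\nabla\phi_t
 -2i\beta\mathsf D_t+(1+\beta^2)[\mathsf D,\mathsf H],
\]
and $[\mathsf D,\mathsf H]=-4\dv(D^2\phi\nabla\,\cdot\,)
+4D^2\phi(\nabla\phi,\nabla\phi)-\Delta^2\phi$. The middle term in the
inequality is thus $\int\mathfrak c$. Finally,
$\langle\mathsf Sv,v\rangle=\int\mathfrak s$ and
\[
 \|\mathsf Sv\|^2\geq-2\operatorname{Re}\langle\mathsf Sv,\lambda v\rangle
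 -\|\lambda v\|^2
 =-\int\bigl(2\lambda\mathfrak s+(\Delta\lambda+\lambda^2)|v|^2\bigr).
\]
Integration in time proves the lemma.
\end{proof}

Let $\eta_0>0$ be a small constant. We call a solution of \eqref{eq:main}
\emph{$\varrho$-tame} on a set if
\[
 \varrho|\nabla u|+\varrho^2|\nabla^2u|+\varrho^3|\partial_t\nabla u|\leq\eta_0
\]
there, and \emph{tame} if this holds with $\varrho=1$. By Lemma
\ref{lem:higher} there is $c_0\in(0,1/5)$ such that
\begin{equation}\label{eq:tame}
 |\nabla u|\leq1/r\mbox{ in }Q(z,r),\quad\varrho\leq c_0r
 \quad\Longrightarrow\quad u\mbox{ is $\varrho$-tame at }z .
\end{equation}

Let $u$ be tame, $a\in N$ and $w:=u-a$. Then $|w|+|\nabla w|\leq C$.
Since $|A(u)-A(a)|\leq C|w|$, equation \eqref{eq:div} gives
\begin{equation}\label{eq:ineq}
 |w_t-A(a)\Delta w|\leq C\eta_0(|w|+|\nabla w|).
\end{equation}
The same inequality holds, with another $C$, for $\omega w$, where
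$\omega:=\exp(-\eta_0(1+|x'|^2)^{1/2})$. We fix $\eta_0$ so that the coefficient
is at most $1/8$ in both cases. A unitary change of variables diagonalizes
$A(a)$, with eigenvalues $1+i\beta$. Let $b$ bound $1+\beta^2$ for all of them,
uniformly in $a$.

Let $0\leq\chi\leq1$ be a compactly supported cut-off which vanishes near
$t=t_-$. Let $Z$ be the set where $\chi$ is not locally constant. Suppose that,
for all $v$ and all these $\beta$,
\begin{equation}\label{eq:pos}
 \cQ\geq\tfrac12\bigl(|\nabla v|^2+(1+|\nabla\phi|^2)|v|^2\bigr)
 \qquad\mbox{on }\operatorname{supp}\chi .
\end{equation}
Then $e^{2\phi}(|W|^2+|\nabla W|^2)\leq4\cQ$. Apply Lemma \ref{lem:gen} to the
components of $W=\chi w$, and use \eqref{eq:s} and \eqref{eq:ineq}.
After absorbing the lower order terms we obtain
\begin{equation}\label{eq:carl}
\begin{aligned}
 \iint_{\{\chi=1\}}e^{2\phi}(|w|^2+|\nabla w|^2)
 &\leq C\iint_Ze^{2\phi}(|w|^2+|\nabla w|^2)\\
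 &\quad+C\int_{t=t_+}(|\phi_t|+|\nabla\phi|^2)e^{2\phi}|\chi w|^2\,dx,
\end{aligned}
\end{equation}
where $C$ depends on $\|\chi\|_{C^2}$. The same estimate holds for $\omega w$.
We use it with three weights. In each case $\|\chi\|_{C^2}\leq C$.

\begin{lemma}[Gaussian decay]\label{lem:gauss}
There is $t_1\in(0,1/4)$ with the following property. If $R\geq4$, $u$ is tame in
$B(R)\times[-1,0]$ and $|w(\cdot,0)|\leq e^{-R^2}$ in $B(R)$, then
\[
 \int_{-t_1}^0\int_{B(2)}(|w|^2+|\nabla w|^2)\leq Ce^{-R^2/4}.
\]
\end{lemma}

\begin{proof}
On $B(R)\times[-1/\Lambda,0]$ take $\phi=R^2e^{\Lambda t}-|x|^2$ and $\lambda=9b$.
By \eqref{eq:s},
\[
 \cQ\geq|\nabla v|^2
 +\bigl[\Lambda(\Lambda-18b)e^{\Lambda t}R^2-Cb^2R^2\bigr]|v|^2 .
\]
Thus \eqref{eq:pos} holds for a large constant $\Lambda$. Choose $\chi=1$ on
$B(R-1)\times[-1/(2\Lambda),0]$, and put $t_1:=1/(4\Lambda)$.
On $Z$ we have $\phi\leq\max\{2R,e^{-1/2}R^2\}\leq0.61R^2$.
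On $B(2)\times[-t_1,0]$ we have $\phi\geq0.77R^2-4$.
The last term of \eqref{eq:carl} is at most $CR^{n+2}$.
The integral to be estimated is therefore at most $CR^{n+2}e^{-0.32R^2}$.
\end{proof}

\begin{proposition}[Backward uniqueness]\label{pro:BU}
There are $\epsilon\in(0,1)$ and $L_*>0$ with the following property.
If $u$ is tame in $\{x_1>0\}\times[-1,0]$ and $|\nabla u(\cdot,0)|\leq e^{-L}$
in $\{x_1>0\}$, with $L\geq L_*$, then
\[
 |\nabla u|\leq e^{-L^{1/3}}\qquad\mbox{in }\{x_1\geq5\}\times[-\epsilon,0].
\]
\end{proposition}

\begin{proof}
By translation it suffices to prove the bound at $x_0=(5,0)\in\R\times\R^{n-1}$.
Put
\[
 a:=u(x_0,0),\qquad R:=\tfrac12L^{\frac12},\qquad
 \epsilon:=t_1^2/64,\qquad \kappa:=\epsilon R/16 .
\]
For large $L$ we have $|w(\cdot,0)|\leq CR^3e^{-L}\leq e^{-(R+1)^2}$ in
$\{x_1>0\}\cap B(3R^3)$. Apply Lemma \ref{lem:gauss} in the balls $B(y,y_1)$,
and use the trivial bound when $y_1<4$. This gives
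\begin{equation}\label{eq:gdecay}
 \int_{-t_1}^0\int_{B(y,2)\cap\{x_1>0\}}(|w|^2+|\nabla w|^2)\leq Ce^{-y_1^2/4}
 \qquad(0\leq y_1\leq R,\ |y'|\leq R^3).
\end{equation}

For $-t_1\leq t\leq0$ write $s:=\epsilon-t\in(0,1)$. Take $\lambda=1/s$ and
\[
 \phi=\frac{\kappa x_1}s+\kappa^2\theta(s),\qquad
 s\theta(s):=\begin{cases}0&\mbox{if }s\leq2\epsilon,\\
 \log\frac s{2\epsilon}-\frac s{2\epsilon}+1&\mbox{if }s\geq2\epsilon.
 \end{cases}
\]
Then $\theta\in C^{1,1}$, $\theta\leq0$ and $(s\theta)''\geq-s^{-2}$. Also
$\theta\leq-1/(4\epsilon)$ for $s\geq t_1/2$. We compute
\begin{align*}
 \mathfrak c&=\Bigl(\frac{2\kappa x_1}{s^3}+\kappa^2\theta''
 +\frac{4\kappa^2}{s^3}\Bigr)|v|^2+\frac{4\beta\kappa}{s^2}j_1,\\
 2\lambda\mathfrak s&=\Bigl(\frac{2\kappa x_1}{s^3}-\frac{2\kappa^2\theta'}s
 +\frac{2\kappa^2}{s^3}\Bigr)|v|^2+\frac{4\beta\kappa}{s^2}j_1
 -\frac2s|\nabla v|^2 .
\end{align*}
The terms containing $x_1$ and $\beta$ cancel, and so
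\[
 \cQ\geq\frac2s|\nabla v|^2+\Bigl(\frac{\kappa^2}{s^3}-\frac1{s^2}\Bigr)|v|^2 .
\]
This implies \eqref{eq:pos} as soon as $\kappa\geq2$.

Apply \eqref{eq:carl} to $\omega w$. Choose $\chi$ supported in
$\{0<x_1<R,\ |x'|<R^3,\ t>-t_1\}$ and equal to one on
$\{1\leq x_1\leq R-1,\ |x'|\leq R^3-1,\ t\geq-t_1/2\}$.
On its support, $2\phi\leq2\kappa R/\epsilon=R^2/8$.
We estimate the terms on the right side of \eqref{eq:carl}.
\begin{itemize}
\item The final time contributes at most $C$, by the bound for $w(\cdot,0)$.
\item The region $|x'|\geq R^3-1$ contributes at most $C$, because of $\omega$.
\item The region $x_1\geq R-1$ contributes at most $C$, by \eqref{eq:gdecay}.
\item Where $t\leq-t_1/2$, we have
$2\phi\leq4\kappa x_1/t_1-\kappa^2/(2\epsilon)$. By \eqref{eq:gdecay} and
$4\kappa y_1/t_1-y_1^2/4\leq16\kappa^2/t_1^2=\kappa^2/(4\epsilon)$, this region
contributes at most $CR^Ce^{C\kappa-\kappa^2/(4\epsilon)}\leq C$.
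\item The region $x_1\leq1$ contributes at most $Ce^{2\kappa/\epsilon}$.
\end{itemize}
On $B(x_0,1)\times[-\epsilon,0]$ we have $2\phi\geq4\kappa/\epsilon$. Therefore
\[
 \int_{-\epsilon}^0\int_{B(x_0,1)}|\nabla u|^2
 \leq Ce^{-2\kappa/\epsilon}=Ce^{-R/8}.
\]
By tameness, $\nabla u$ is Lipschitz in $(x,t)$. Hence
$|\nabla u(x_0,t)|\leq Ce^{-c\sqrt L}$ for $-\epsilon\leq t\leq0$,
which proves the proposition.
\end{proof}

\begin{proposition}[Unique continuation]\label{pro:UC}
There are $c_1\in(0,1)$ and $L_*>0$ with the following property. If $u$ is tame in
$B(4)\times[-1,1]$ and $|\nabla u|\leq e^{-L}$ in $B(1)\times[-1,1]$, with
$L\geq L_*$, then $|\nabla u(\cdot,0)|\leq e^{-c_1L}$ in $B(2)$.
\end{proposition}

\begin{proof}
Let $a:=u(0,0)$. Testing \eqref{eq:div} against a fixed function in
$C_0^\infty(B(1))$ shows that $|w|\leq Ce^{-L}$ in $B(1)\times[-1,1]$.
For $1/2\leq|x|\leq4$ take
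\[
 \phi=\sigma\bigl(|x|^{-\Lambda}-2^{\Lambda+2}t^2\bigr),\quad
 \Lambda:=5b^2,\quad\sigma:=2^{-\Lambda}L,\quad
 g:=\sigma\Lambda|x|^{-\Lambda-2},\quad\lambda:=5bg .
\]
Then $\nabla\phi=-gx$. The Hessian $D^2\phi$ has radial eigenvalue
$(\Lambda+1)g$ and tangential eigenvalues $-g$. By \eqref{eq:s},
\[
 \cQ\geq bg|\nabla v|^2
 +\bigl[(4(\Lambda+1)-20b^2)g^3|x|^2-C\sigma^2\bigr]|v|^2 ,
\]
so \eqref{eq:pos} holds for large $L$. Choose $\chi$ supported in
$\{1/2<|x|<4,\ |t|<1\}$ and equal to one on $\{1\leq|x|\leq3,\ |t|\leq1/2\}$.
The part of $Z$ in $\{|x|\leq1\}$ contributes at most $C$ to \eqref{eq:carl}.
On the rest of $Z$ we have $\phi\leq3^{-\Lambda}\sigma$.
For a small constant $c>0$, we have $\phi\geq(3^{-\Lambda}+c)\sigma$ on
$\{1\leq|x|\leq5/2,\ |t|\leq c\}$. The $L^2$-norm of $\nabla u$ on this set is
therefore at most $Ce^{-c\sigma}$. The Lipschitz bound for $\nabla u$ completes
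the proof.
\end{proof}

\section{Proof of main quantitative estimate}\label{sec:prmain}
We first show that the unit scale leaves a trace at the final time.

\begin{proposition}\label{pro:trace}
There are $C_1,M_0>0$ with the following property. Assume \eqref{eq:weak} on
$[-2,0]$ with $M\geq M_0$, and suppose that $|\nabla u(\cdot,0)|\geq1$ somewhere.
Put $L_0:=\exp(M^{C_1})$. Then $|\nabla u(\cdot,0)|>e^{-2L_0}$ on some ball of
radius $e^{-2L_0}$.
\end{proposition}

\begin{proof}
Suppose not. The constants $C$ below do not depend on $C_1$, which is chosen last.

\noindent\textbf{Step 1: concentration next to a half-space of regularity}

Let $\eta$, $\hat t$ and $t_*$ be as in Proposition \ref{pro:half}, so that
$\eta\geq M^{-C}$. Put $I:=[t_*-\eta/4,t_*]$. By \eqref{eq:conc} with
$r=\eta^{1/2}/2$,
\begin{equation}\label{eq:lower}
 \int_I\int_{B(1)}|\nabla u|^2\geq M^{-C_2}
\end{equation}
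for a constant $C_2$. Lemma \ref{lem:higher} gives
$|\nabla^2u(\cdot,0)|\leq M^C$ in $\{x_1>9/2\}$. Our assumption therefore implies
\[
 |\nabla u(\cdot,0)|\leq e^{-L_0}\qquad\mbox{in }\{x_1>5\}.
\]

\noindent\textbf{Step 2: iterated backward uniqueness}

Set $s_0:=0$ and $h_0:=5$. Given $s_m$ and $h_m$, define
\begin{gather*}
 \ell_m:=s_m-(\hat t-\eta),\qquad\varrho_m:=\tfrac12c_0\ell_m^{1/2},\\
 s_{m+1}:=s_m-\epsilon\varrho_m^2,\qquad h_{m+1}:=h_m+5\varrho_m,\qquad
 L_{m+1}:=L_m^{1/4}.
\end{gather*}
The numbers $\ell_m\leq1$ decrease geometrically, so $h_m\leq h_*$ for a constant
$h_*$. The first index $m_*$ with $\ell_{m_*}\leq\eta/2$ satisfies
$m_*\leq C\log M$. For $m\leq m_*$ we thus have $\varrho_m\geq M^{-C}$ and
\[
 L_m\geq L':=L_0^{4^{-m_*}}\geq\exp(M^{C_1-C}).
\]
By \eqref{eq:tame} with $r=\ell_m^{1/2}/2$, the solution is $\varrho_m$-tame in
$\{x_1>h_m\}\times[s_m-\varrho_m^2,s_m]$. Suppose that
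$|\nabla u(\cdot,s_m)|\leq e^{-L_m}$ in $\{x_1>h_m\}$. Proposition \ref{pro:BU},
applied at scale $\varrho_m$, gives
\[
 |\nabla u|\leq\varrho_m^{-1}e^{-L_m^{1/3}}\leq e^{-L_{m+1}}
 \qquad\mbox{in }\{x_1>h_{m+1}\}\times[s_{m+1},s_m].
\]
By induction,
\begin{equation}\label{eq:small}
 |\nabla u|\leq e^{-L'}\qquad\mbox{in }\{x_1>h_*\}\times[\hat t-\eta/2,0].
\end{equation}

\noindent\textbf{Step 3: tubes of regularity}

Since $K\leq CM^n$, we can choose $\varrho=M^{-C}$ so small that
$\varrho\leq M^{-1}$, $\varrho^2\leq\eta/4$ and
\begin{equation}\label{eq:rho}
 M^2(K\varrho^{n-1})^{1-\frac2n}+M^2\varrho^2\leq M^{-C_2-1}.
\end{equation}
Fix $t\in I$ with $t\leq t_*-\varrho^2$. By Lemma \ref{lem:cover}, we have
$|\nabla u|<1/\varrho$ during $[t-\varrho^2/2,t+\varrho^2/2]$ outside $K$ balls of
radius $2\varrho$. Let $U(t)$ be the set of $x\in B(1)$ for which the line
$x+\R e_1$ passes within distance $3\varrho$ of one of their centers.
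Then $|U(t)|\leq CK\varrho^{n-1}$.

Let $x\in B(1)\setminus U(t)$ and put $r:=\varrho^3$. By \eqref{eq:tame}, $u$ is
$r$-tame at all points within distance $\varrho/2$ of the line $x+\R e_1$ and at
all times in $[t-\varrho^2/4,t+\varrho^2/4]$.

\noindent\textbf{Step 4: iterated unique continuation}

Let $k_*:=\lceil(h_*+2)/r\rceil\leq M^C$, and define
\[
 D_k:=B(x+kre_1,r)\times[t-kr^2,t+kr^2],\qquad0\leq k\leq k_* .
\]
For large $M$ we have $4r\leq\varrho/2$ and $(k_*+1)r^2\leq\varrho^2/4$.
The cylinder $D_{k_*}$ lies in the region of \eqref{eq:small}.
Suppose that $r|\nabla u|\leq e^{-L}$ in $D_k$, with $L\geq L_*$ and $k\geq1$.
Apply Proposition \ref{pro:UC} at scale $r$, centered at $x+kre_1$ and at each
time in $[t-(k-1)r^2,t+(k-1)r^2]$. This gives $r|\nabla u|\leq e^{-c_1L}$ in
$D_{k-1}$. We now fix $C_1$ so large that $c_1^{k_*}L'\geq M$.
After $k_*$ steps we obtain
\[
 |\nabla u(x,t)|\leq M^Ce^{-M}\qquad\mbox{for }x\in B(1)\setminus U(t).
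\]

\noindent\textbf{Step 5: conclusion}

Use \eqref{eq:holder} on $U(t)$, and on all of $B(1)$ for the times
$t>t_*-\varrho^2$. Together with \eqref{eq:rho} and Step 4, this yields
\[
 \int_I\int_{B(1)}|\nabla u|^2\leq CM^{-C_2-1}+M^Ce^{-2M}.
\]
For large $M$ this contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:main}]
Put $\delta_1:=e^{-2L_0}$ and $C_0:=C_1+1$. For large $M$ we have
$\delta\leq\min\{\delta_1,|B(1)|\delta_1^{2n}\}$. Given $\lambda$ in the stated
range, let $r:=\delta_1/\lambda$. Then $2r^2<t$ and
$r\|\nabla u(\cdot,t)\|_{L^\infty}>1$. Proposition \ref{pro:trace} applies to
$(x,s)\mapsto u(rx,t+r^2s)$. It shows that $|\nabla u(\cdot,t)|>\lambda$ on a ball
of radius $\delta_1r=\delta_1^2/\lambda$, which proves the claim.
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Suppose that both the $L^{n,p}$-norm and the $L^{n,\infty}$-norm of $\nabla u$ are
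at most $M$ on $(0,t]$. Summing over the levels $\lambda$ in Proposition
\ref{pro:main}, we find
\[
 M^p\geq\delta^{p/n}\log\bigl(\delta t^{\frac12}
 \|\nabla u(\cdot,t)\|_{L^\infty}\bigr).
\]
If $M$ is large in terms of $p$, it follows that
\begin{equation}\label{eq:triple}
 t^{\frac12}\|\nabla u(\cdot,t)\|_{L^\infty}\leq\exp\exp\exp(M^{C_0+1}).
\end{equation}

Let $c:=1/(2C_0+2)$ and $\ell(t):=\log\log\log(1/(T-t))$, and suppose that the
upper limit in the theorem is finite. After moving the initial time close to $T$,
we may assume that both norms are at most $C'\ell(t)^c$ on $(0,t]$ for every $t$,
with $C'$ depending on $u$ and $p$. For $t$ near $T$ we can then take
$M=(\ell(t)-1)^{2c}$ in \eqref{eq:triple}. This gives
\[
 t^{\frac12}\|\nabla u(\cdot,t)\|_{L^\infty}
 \leq\exp\Bigl(\bigl(\log\tfrac1{T-t}\bigr)^{1/e}\Bigr)
 =o\bigl((T-t)^{-\frac12}\bigr),
\]
in contradiction with Lemma \ref{lem:leray}.
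\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
By the layer-cake formula, Proposition \ref{pro:main} and Lemma \ref{lem:leray},
\[
 \int_{\{|\nabla u|>t^{-1/2}\}}|\nabla u|^n\,dx
 \geq n\delta\log\bigl(\delta t^{\frac12}\|\nabla u(\cdot,t)\|_{L^\infty}\bigr)
 \geq n\delta\log\Bigl(c\delta\sqrt{\tfrac t{T-t}}\Bigr).
\]
If $t/(T-t)\geq(c\delta)^{-4}$, the right side is at least
$\frac{n\delta}4\log\frac t{T-t}$. The theorem follows with $C=C_0+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}]
Let $E_0:=\int_{\T^n}|\nabla u_0|^2$. For each $\kappa>0$, the Galerkin
construction of \cite{AS92} gives a periodic solution of \eqref{eq:pen} with data
$u_0$ and
\[
 |u|\leq1,\qquad\sup_{t>0}\int_{\T^n}\mu\leq E_0,\qquad
 \iint|u_t|^2\leq CE_0 .
\]
This construction works in every dimension. Indeed, the projected equation can be
solved for $u_t$ because $u\times u_t$ is skew-symmetric in $u_t$. Multiplication
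by $u_t$ gives the last two bounds, which allow passage to the limit. Testing the
limit with $u-u/\max\{1,|u|\}$ gives $|u|\leq1$. The equation then shows that
$\nabla^2u\in L^2_{\rm loc}$.

Choose $\kappa_k\to0$ so that the solutions $u_k$ converge weakly in
$H^1_{\rm loc}$ to a map $u$, and their energy densities converge weakly to a
measure $\nu$. Then $|u|=1$, $u(\cdot,0)=u_0$ and
$\nu(\T^n\times I)\leq E_0|I|$ for every interval $I$. Take the cross product of
\eqref{eq:pen} with $u_k$ and pass to the limit to get
\[
 u\times u_t+\beta u_t=(1+\beta^2)\dv(u\times\nabla u).
\]
Testing this identity with $u\times\varphi$ gives
$u_t-\beta u\times u_t=(1+\beta^2)(\Delta u+|\nabla u|^2u)$.
The two identities together show that $u$ is a weak solution.

Let $\Sigma$ consist of the points $(x,t)$ with $t>0$ such that
\[
 \nu\bigl(\overline{B(x,r)}\times[t-r^2,t+r^2]\bigr)\geq2^{-n}\eps_2r^n
 \qquad\mbox{for all }0<r<\min\{t^{1/2},1/4\}.
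\]
This set is relatively closed. Vitali's covering lemma shows that its parabolic
$n$-dimensional measure is locally finite. A time slice of $\Sigma$ contains the
centers of at most $CE_0r^{2-n}$ disjoint balls of radius $r$, which gives the
assertion about slices.

Let $z\notin\Sigma$. There is $r>0$ such that $\cE_{\kappa_k}(z',r/2)\leq\eps_2$
for all large $k$ and all $z'$ near $z$. Iterate Lemma \ref{lem:decaypen} down to
the scale $\kappa_k/\eps_2$, use the analogue of \eqref{eq:energy2}, and let
$k\to\infty$. For some $\sigma>0$ we obtain
\[
 \varrho^{-n}\iint_{Q(z',\varrho)}\bigl(|\nabla u|^2+\varrho^2|u_t|^2\bigr)
 \leq C(\varrho/r)^\sigma\qquad(0<\varrho\leq r/4).
\]
By Poincar\'e's inequality and Campanato's criterion, $u$ is H\"older continuous
near $z$. We now use the following regularity result of Giaquinta and Struwe
\cite{GS82}: a H\"older continuous weak solution of
$u_t-\dv(A(u)\nabla u)=O(|\nabla u|^2)$, with $A$ smooth and
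$A\xi\cdot\xi\geq|\xi|^2$, has a locally H\"older continuous gradient.
Schauder estimates then show that $u$ is smooth near $z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS92} F. Alouges and A. Soyeur,
\emph{On global weak solutions for Landau--Lifshitz equations: existence and
nonuniqueness}, Nonlinear Anal. 18 (1992), 1071--1084.

\bibitem{BMT24} T. Barker, H. Miura and J. Takahashi,
\emph{Critical norm blow-up rates for the energy supercritical nonlinear heat
equation}, arXiv preprint, December 2024.

\bibitem{BPo26} T. Barker and H. Popkin,
\emph{Quantitative estimates for the forced Navier--Stokes equations and
applications}, arXiv:2602.09951.

\bibitem{BP21} T. Barker and C. Prange,
\emph{Quantitative regularity for the Navier--Stokes equations via spatial
concentration}, Comm. Math. Phys. 385 (2021), 717--792.

\bibitem{CS89} Y. Chen and M. Struwe,
\emph{Existence and partial regularity results for the heat flow for harmonic
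maps}, Math. Z. 201 (1989), 83--103.

\bibitem{DW07} S. Ding and C. Wang,
\emph{Finite time singularity of the Landau--Lifshitz--Gilbert equation},
Int. Math. Res. Not. (2007), rnm012.

\bibitem{EKPV08} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega,
\emph{Hardy's uncertainty principle, convexity and Schr\"odinger evolutions},
J. Eur. Math. Soc. 10 (2008), 883--907.

\bibitem{ESS03} L. Escauriaza, G. Seregin and V. \v{S}ver\'ak,
\emph{$L_{3,\infty}$-solutions of the Navier--Stokes equations and backward
uniqueness}, Russian Math. Surveys 58 (2003), 211--250.

\bibitem{Fa99} H. Fan,
\emph{Existence of the self-similar solutions in the heat flow of harmonic maps},
Sci. China Ser. A 42 (1999), 113--132.

\bibitem{GS82} M. Giaquinta and M. Struwe,
\emph{On the partial regularity of weak solutions of nonlinear parabolic systems},
Math. Z. 179 (1982), 437--451.

\bibitem{He72} L. I. Hedberg,
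\emph{On certain convolution inequalities},
Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem{LLW15} J. Lin, B. Lai and C. Wang,
\emph{Global well-posedness of the Landau--Lifshitz--Gilbert equation for initial
data in Morrey spaces}, Calc. Var. Partial Differential Equations 54 (2015),
665--692.

\bibitem{LZ26} H. Lu and J. Zhao,
\emph{Logarithmically improved blow-up criteria for the three-dimensional
incompressible Navier--Stokes--Landau--Lifshitz system with
Dzyaloshinskii--Moriya interaction and $V$-flow}, arXiv:2612.05588.

\bibitem{Me05} C. Melcher,
\emph{Existence of partially regular solutions for Landau--Lifshitz equations in
$\R^3$}, Comm. Partial Differential Equations 30 (2005), 567--587.

\bibitem{Me12} C. Melcher,
\emph{Global solvability of the Cauchy problem for the Landau--Lifshitz--Gilbert
equation in higher dimensions}, Indiana Univ. Math. J. 61 (2012), 1175--1200.

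\bibitem{Mo02} R. Moser,
\emph{Partial regularity for the Landau--Lifshitz equation in small dimensions},
preprint, Max Planck Institute for Mathematics in the Sciences, Leipzig, 2002.

\bibitem{Mo15} R. Moser,
\emph{An $L^p$ regularity theory for harmonic maps},
Trans. Amer. Math. Soc. 367 (2015), 1--30.

\bibitem{Pa22} S. Palasek,
\emph{A minimum critical blowup rate for the high-dimensional Navier--Stokes
equations}, J. Math. Fluid Mech. 24 (2022), Paper No. 108.

\bibitem{Sc96} W. Schlag,
\emph{Schauder and $L^p$ estimates for parabolic systems via Campanato spaces},
Comm. Partial Differential Equations 21 (1996), 1141--1175.

\bibitem{St88} M. Struwe,
\emph{On the evolution of harmonic maps in higher dimensions},
J. Differential Geom. 28 (1988), 485--502.

\bibitem{Ta21} T. Tao,
\emph{Quantitative bounds for critically bounded solutions to the Navier--Stokes
equations}, Proc. Sympos. Pure Math. 104, Amer. Math. Soc., 2021, 149--193.

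\bibitem{Wa06} C. Wang,
\emph{On Landau--Lifshitz equation in dimensions at most four},
Indiana Univ. Math. J. 55 (2006), 1615--1644.

\bibitem{Wa08} C. Wang,
\emph{Heat flow of harmonic maps whose gradients belong to $L^n_xL^\infty_t$},
Arch. Ration. Mech. Anal. 188 (2008), 351--369.

\end{thebibliography}

\end{document}
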